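\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title{Reflection groups and atypical periodic Teichm\"uller geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct two affine invariant manifolds of rank two from branched
covers of the sphere whose monodromy groups are the reflection groups
$H_3$ and $F_4$. The first lies in genus $8$, is defined over
$\Q(\sqrt5)$ and contains the unfolding of the $(3,4,13)$-triangle. This
proves a conjecture of Delecroix and R\"uth. The second lies in genus $13$
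and is defined over $\Q$. It contains infinitely many primitive
Teichm\"uller curves with any prescribed real quadratic trace field.
Infinitely many primitive Teichm\"uller curves were previously known only
in genus $2$, $3$ and $4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal{Q}=\mathcal{H}(k_1,\dots,k_s)$ be the stratum of abelian
differentials $(X,\omega)$ of genus $g$ with zeros of orders
$k_1,\dots,k_s$. The group $GL^+(2,\R)$ acts on $\mathcal{Q}$, and the
diagonal subgroup of $SL(2,\R)$ acts as the \emph{Teichm\"uller flow}.
Eskin, Mirzakhani and Mohammadi \cite{EMM15} showed that the orbit closures
of $GL^+(2,\R)$ are \emph{affine invariant manifolds}: in period
coordinates they are cut out by real linear equations. The smallest field
over which these equations can be written is the \emph{field of
definition}. The \emph{rank} is half the dimension of the image of the
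tangent space in absolute cohomology. A closed orbit projects to a
\emph{Teichm\"uller curve} in the moduli space $\mathcal{M}_g$.

Hamenst\"adt \cite{H17} and, independently, Eskin, Filip and Wright
\cite{EFW18} proved that $\mathcal{Q}$ contains only finitely many affine
invariant manifolds of rank at least two. Hamenst\"adt used this to show
that for $g\geq 3$, a typical periodic orbit of the Teichm\"uller flow lies
in no proper affine invariant submanifold of its component of
$\mathcal{Q}$. These results do not say which exceptional manifolds exist.

The obvious examples of rank at least two are strata of abelian or
quadratic differentials and loci of covers of these. The only other
examples in the literature are the gothic locus of McMullen, Mukamel and
Wright \cite{MMW17} and its relatives, constructed with Eskin
\cite{EMMW20}. All of them come from dihedral covers of the sphere. We
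show that two exceptional reflection groups give examples as well.

\begin{theo}\label{main}
\begin{enumerate}
\item The stratum $\mathcal{H}(12,2)$ in genus $8$ contains an affine
invariant manifold $\mathcal{N}$ of dimension four and rank two with field
of definition $\Q(\sqrt5)$. It contains the unfolding of the triangle with
angles $\frac{3\pi}{20},\frac{4\pi}{20},\frac{13\pi}{20}$.
\item The stratum $\mathcal{H}(2^{12})$ in genus $13$ contains an affine
invariant manifold $\mathcal{F}$ of dimension four and rank two with field
of definition $\Q$.
\end{enumerate}
Neither manifold consists of covers of translation surfaces of smaller
genus, and neither is the lift of a stratum of quadratic differentials.
\end{theo}

The $(3,4,13)$-triangle was singled out by Delecroix and R\"uth
\cite{DR21} in a computer search. They gave a computer assisted proof that
the orbit closure of its unfolding has dimension at least four
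\cite[Theorem 1.2]{DR21}. They conjectured that the dimension is exactly
four and that the field of definition is $\Q(\sqrt5)$
\cite[Conjecture 1.1]{DR21}. The first part of Theorem \ref{main} is the
missing upper bound, so we obtain

\begin{cor}\label{triangle}
The conjecture of Delecroix and R\"uth is true. The orbit closure of the
unfolding of the $(3,4,13)$-triangle equals $\mathcal{N}$.
\end{cor}

Call an abelian differential \emph{primitive} if it is not pulled back from
a surface of smaller genus, and call a Teichm\"uller curve primitive if it
is generated by such a differential. For $g\geq3$, only finitely many
Teichm\"uller curves in $\mathcal{M}_g$ are \emph{algebraically} primitive,
that is, have a trace field of degree $g$ \cite{H17,EFW18}. Lee
\cite{L26} recently obtained classification results for these in the
hyperelliptic components of strata.

There are infinitely many primitive Teichm\"uller curves in genus $2$
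\cite{C04,McM03} and in genus $3$ and $4$ \cite{McM06,MMW17,EMMW20}. In
each genus $g\geq 5$ only finitely many were known, those of Bouw and
M\"oller \cite{BM10}, and it was open whether an infinite family exists in
any such genus. We refer to McMullen's survey \cite{McM23} for this
problem. The second part of Theorem \ref{main} leads to such a family.

\begin{theo}\label{curves}
For every real quadratic field $K$, the moduli space $\mathcal{M}_{13}$
contains infinitely many primitive Teichm\"uller curves with trace field
$K$.
\end{theo}

The periodic orbits in $\mathcal{F}$ behave like those in $\mathcal{H}(2)$,
and unlike the typical periodic orbits of \cite{H17}.

\begin{cor}\label{periodic}
Every periodic orbit of the Teichm\"uller flow on $\mathcal{F}$ is
contained in a closed $GL^+(2,\R)$-orbit.
\end{cor}

The principle that a large enough family of eigenforms is an orbit closure
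is due to McMullen \cite{McM03,McM06} and was developed in
\cite{MMW17,EMMW20}. Apisa \cite{A23}, inspired by work of Delecroix,
R\"uth and Wright, formulated it for Hecke correspondences on Hurwitz
spaces and recovered the known examples in this way. Correspondences
attached to Weyl groups were studied by Kanev \cite{K95}. What is new here
are the two families. Neither fills out a Hurwitz space. Each lies over a
special locus on which the covering map is the quotient of two eigenforms,
and the work consists in showing that this locus exists.

We do not classify the manifolds of rank two, and we do not know whether
there are infinitely many primitive Teichm\"uller curves in genus $5$. The
only computer assisted input is the lower bound of \cite{DR21}, which is
used for Corollary \ref{triangle} and nowhere else.

\medskip\noindent
{\bf Plan of the paper:} Section \ref{eigen} contains the criterion by
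which we recognize affine invariant manifolds. In Section \ref{icos} we
obtain $\mathcal{N}$ by deforming a cyclic cover of degree $10$ into
icosahedral covers of degree $12$. In Section \ref{weyl} we obtain
$\mathcal{F}$ from explicit rational curves in the orbit space of the Weyl
group of type $F_4$. Section \ref{teich} completes the proof of Theorem
\ref{main} and contains the proofs of Theorem \ref{curves} and Corollary
\ref{periodic}. The invariant theory needed in Section \ref{weyl} is worked
out in an appendix.

\section{Eigenforms and affine invariant manifolds}\label{eigen}

In this section we adapt the method of \cite{McM03,MMW17,A23} to our needs.
Dimensions are complex, and we do not normalize the area.

Let $S$ be a closed oriented surface and let $\Sigma\subset S$ be a finite
set. Let $\tilde{\mathcal{Q}}$ be the space of marked differentials in the
stratum $\mathcal{Q}$, with zero set $\Sigma$. The period map
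\[{\rm Per}:\tilde{\mathcal{Q}}\to H^1(S,\Sigma;\C)\]
is locally biholomorphic, and $\mathcal{Q}$ is the quotient of
$\tilde{\mathcal{Q}}$ by a properly discontinuous group of mapping classes.
Denote by $p$ the projection to $H^1(S;\C)$.

Let $\iota$ be a mapping class of $(S,\Sigma)$ which fixes every point of
$\Sigma$. Let $T$ be an endomorphism of $H^1(S;\Z)$ which is self-adjoint
for the intersection form, and let $\theta$ be a real root of its
characteristic polynomial, of multiplicity $n$. Define
$\mathcal{E}(\iota,T)\subset\tilde{\mathcal{Q}}$ by the conditions
\[\iota\cdot(X,\omega)=(X,-\omega),\qquad
T(H^{1,0}(X))\subset H^{1,0}(X),\qquad T\omega=\theta\omega.\]
This is a closed analytic set. Its periods lie in the space
\[V=\{c\in H^1(S,\Sigma;\C)\mid \iota^*c=-c,\ Tp(c)=\theta p(c)\}.\]
As $\iota$ acts trivially on the kernel of $p$, the map $p$ embeds $V$ into
$\ker(T-\theta)$. In particular, $\dim V\leq n$.

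\begin{proposition}\label{criterion}
Let $Z$ be a complex analytic space of dimension at least $n$ at a point
$z_0$. Let $f:Z\to\mathcal{E}(\iota,T)$ be holomorphic, and assume that
$z_0$ is isolated in its fibre. Let $\tilde{\mathcal{C}}$ be the connected
component of ${\rm Per}^{-1}(V)$ through $f(z_0)$. Then
$\tilde{\mathcal{C}}\subset\mathcal{E}(\iota,T)$, and
$\tilde{\mathcal{C}}$ projects onto an affine invariant manifold of
dimension $n$ and rank $n/2$ with field of definition $\Q(\theta)$.
\end{proposition}

\begin{proof}
The germ of $f$ at $z_0$ is finite, so $\mathcal{E}(\iota,T)$ has dimension
at least $n$ at $f(z_0)$. Near this point it is contained in the connected
manifold $\tilde{\mathcal{C}}$, whose dimension is $\dim V\leq n$. Hence
$\dim V=n$, and $\tilde{\mathcal{C}}\subset\mathcal{E}(\iota,T)$ by
analytic continuation. Since $V$ is defined over $\R$, the set
$\tilde{\mathcal{C}}$ is $GL^+(2,\R)$-invariant.

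We claim that its images under the mapping class group form a locally
finite family. Each image is a connected component of a set
$\mathcal{E}(\iota',T')$, where $(\iota',T')$ is conjugate to $(\iota,T)$.
Assume that this set meets a given compact subset of
$\tilde{\mathcal{Q}}$, in a point $(X,\omega)$. Proper discontinuity leaves
finitely many choices for $\iota'$. The endomorphism $T'$ is self-adjoint
and commutes with the Hodge star operator of $X$, so it is symmetric for
the Hodge inner product. Its operator norm therefore equals the spectral
radius of $T$. Hodge norms are uniformly equivalent over a compact set and
$T'$ is integral, so there are finitely many choices for $T'$. Finally, a
closed analytic set has only finitely many components which meet a compact
set. The claim follows.

Thus the projection of $\tilde{\mathcal{C}}$ to $\mathcal{Q}$ is closed and
invariant. By \cite{EMM15}, such a set is a finite union of affine
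invariant manifolds. As the image of a connected complex manifold, it is a
single one. Its tangent space is $V$, on which $p$ is injective, so its
rank is $n/2$. The space $V$ is defined over $\Q(\theta)$. Any field over
which it is defined contains $\theta$, because $T$ is rational and acts on
$p(V)$ by this scalar.
\end{proof}

From now on we identify $V$ with $\ker(T-\theta)$. The endomorphisms $T$
will be obtained as follows. Let $x:X\to\PP^1$ be a connected branched
cover with general fibre $\Omega$ and local monodromies $g_1,\dots,g_k$.
Over a small disc free of branch points, a one-form on $X$ is a one-form
with values in $\C^\Omega$, its \emph{vector of branches}.

\begin{lemma}\label{hecke}
Let $M$ be a symmetric integral $\Omega\times\Omega$ matrix which commutes
with the monodromy. Then $M$ induces a self-adjoint endomorphism $T$ of
$H^1(X;\Z)$ which preserves $H^{1,0}(X)$ and acts on vectors of branches by
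$M$. If $E=\ker(M-\theta)$ does not contain the constant functions, then
the multiplicity of $\theta$ as an eigenvalue of $T$ equals
\[\sum_{j=1}^k\dim(E/E^{g_j})-2\dim E.\]
\end{lemma}

\begin{proof}
The orbits of the monodromy group on $\Omega\times\Omega$ correspond to the
components of the normalization of $X\times_{\PP^1}X$. The matrix $M$ is an
integral combination of their characteristic functions. Let $T$ be the same
combination of the operators $({\rm pr}_1)_*{\rm pr}_2^*$ of these
components. It acts on holomorphic forms as stated. Taking adjoints
exchanges the two projections, so $T$ is self-adjoint.

Equivalently, $T$ is induced by the action of $M$ on the sheaf $x_*\C$.
This sheaf is a direct sum of eigensheaves. The eigensheaf for $\theta$ has
stalk $E^{g_j}$ at the $j$-th branch point and stalk $E$ elsewhere. It has
no cohomology in degrees $0$ and $2$, since these groups are exhausted by
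the constant summand of $x_*\C$. The stated number is the negative of its
Euler characteristic.
\end{proof}

The operator $T$ is locally constant when the branch points move without
colliding.

\section{The icosahedral manifold}\label{icos}

In this section we construct the manifold $\mathcal{N}$. Throughout, we put
$\zeta=e^{2\pi i/10}$.

Let $\Omega\subset\R^3$ be the set of vertices of a regular icosahedron
centered at the origin, and let $W\cong A_5\times\{\pm1\}$ be its symmetry
group. This group contains $15$ reflections, and its basic invariants have
degrees $2,6,10$ \cite{Hu90}. Choose a vertex $v$ in each antipodal pair
and let $I_6(u)$ be the product of the six linear forms
$\langle v,u\rangle$ on $\C^3$. It is invariant, since $A_5$ is perfect and
its degree is even. Define invariants $I_2$ and $I_{10}$ by
\begin{equation}\label{jacobi}
\prod_{v\in\Omega}(y-\langle v,u\rangle)
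=y^{12}+I_2y^{10}+\dots-I_{10}y^2+I_6^2 .
\end{equation}
As a polynomial in $y^2$, this is the Jacobian sextic of \cite{Kl84}.

The invariant $I_2$ is a nonzero multiple of $\langle u,u\rangle$ and does
not divide $I_6$. Hence the omitted coefficients, of degrees $4,6,8$, are
polynomials in $I_2,I_6$. The same cannot hold for $I_{10}$, because then
all linear forms on $\C^3$ would be algebraic over $\C(I_2,I_6)$. So
$I_2,I_6,I_{10}$ are coordinates on $\C^3/W$. The polynomial
(\ref{jacobi}) equals $y^2(F_{I_2,I_6}(y)-I_{10})$, where
\[F_{a,b}(y)=y^{10}+ay^8+\dots+b^2y^{-2}\]
is even in $y$, is polynomial in $a,b$, and satisfies $F_{0,0}(y)=y^{10}$.

Define an \emph{icosahedral structure} on a branched cover of degree $12$
to be a locally constant graph structure on its unramified fibres which is
isomorphic to the edge graph of the icosahedron. The monodromy of a cover
with such a structure lies in $W$.

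\begin{lemma}\label{model}
For $(a,b)$ outside a proper algebraic subset of $\C^2$, the map
$F_{a,b}:\PP^1\to\PP^1$ has an icosahedral structure. It has three finite
critical values, each with a reflection as local monodromy, and they tend
to $0$ with $(a,b)$.

If $c$ lies in a fixed compact subset of $\C^*$ and $(a,b)$ is small, then
the fibre over $c$ consists of two antipodal vertices near $0$ and of ten
vertices near the tenth roots of $c$. Two of these ten are adjacent if and
only if the quotient of the corresponding roots is $\zeta^{\pm1}$ or
$\zeta^{\pm2}$.
\end{lemma}

\begin{proof}
Let first $u\neq0$ satisfy $I_2(u)=I_6(u)=0$. Then $u$ is isotropic and
orthogonal to a vertex $v_0$. Thus $\langle v,u\rangle$ is the orthogonal
projection of $v$ to $v_0^\perp$, for some conformal identification of this
real plane with $\C$. The vertices $\pm v_0$ project to $0$. The others
project to a regular decagon, and their adjacencies are as stated.
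Moreover, $u$ lies on no mirror, because the only real plane whose
complexification contains $u$ is $v_0^\perp$, which is not a mirror.

The discriminant of $W$ has degree $30$. It does not vanish at $u$, so up
to a constant factor it is a monic cubic in $I_{10}$. It is also reduced.
For general $(a,b)$, the line $\{I_2=a,I_6=b\}$ in $\C^3/W$ therefore meets
it transversally in three points, each coming from a vector on exactly one
mirror. Over this line, $\C^3\to\C^3/W$ restricts to a $W$-cover with three
branch points, and the local monodromies are reflections. If $b\neq0$, then
$F_{a,b}$ has degree $12$, and by (\ref{jacobi}) it is the associated cover
with fibre $\Omega$. The remaining statements follow from the first
paragraph by continuity.
\end{proof}

Now let $X_0$ be the compact Riemann surface
\[Y^{10}=x^7(x^2-1)^8,\qquad\text{with }\ \omega_0=dx/Y.\]
The function $x$ is a cyclic cover of degree $10$. There is one point $q_0$
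over $0$, one point $q_\infty$ over $\infty$, and there are two points over
each of $\pm1$. Thus $X_0$ has genus $8$, and the divisor of $\omega_0$ is
$12q_\infty+2q_0$. With $\xi=x^2$ we have
\[2\omega_0=\xi^{3/20-1}(\xi-1)^{4/20-1}d\xi ,\]
and $\xi$ and $\omega_0/d\xi$ generate the function field of $X_0$. By the
Schwarz--Christoffel formula, $(X_0,\omega_0)$ is the unfolding of the
$(3,4,13)$-triangle.

Let $\tau$ be the deck transformation which multiplies the local coordinate
$x^{1/10}$ at $q_0$ by $\zeta$. Then $\tau^*\omega_0=\zeta^3\omega_0$. In
the coordinate $s=x^{-1/10}$ at $q_\infty$, the leading term of $\omega_0$
is a multiple of $s^{13}\,ds/s$, and hence $\tau^*s=\zeta s$. Put
$\iota=\tau^5$.

We deform $X_0$ by surgery. Choose small round discs $D_j$ about
$j=0,1,-1$, and let $X^\circ\subset X_0$ be the preimage of the complement
of their union. Then $X_0-X^\circ$ consists of five discs. The disc over
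$D_0$ has a coordinate $y$ with $x=y^{10}$. For $j=\pm1$, the two discs
over $D_j$ are exchanged by $\iota$, and they have coordinates $y$, matched
by $\iota$, with $x=j+y^5$. For $t=(t_0,t_1,t_{-1},a,b)$ in a small
polydisc $U$ about $0\in\C^5$, replace these functions by
\begin{equation}\label{surgery}
x=t_0+F_{a,b}(y)\qquad\text{and}\qquad x=j+y^5-5t_jy^3+5t_j^2y .
\end{equation}
On a thin annulus about the boundary of each disc, the new function is the
composition of the old one with a unique holomorphic embedding close to the
identity. Use these embeddings to glue the discs back to a neighborhood of
$X^\circ$.

The result is a holomorphic family of compact Riemann surfaces
$X_t\supset X^\circ$ of genus $8$ over $U$. We identify their cohomology
groups. Each $X_t$ carries a meromorphic function $x$, and $\iota$ extends
to $X_t$ because $F_{a,b}$ is even. This involution fixes $q_\infty$ and
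the center $y=0$ of the first disc, which we again call $q_0$. The polar
divisor of $x$ is $10q_\infty$ if $b=0$, and it is $10q_\infty+2q_0$ if
$b\neq0$.

Call $t$ \emph{general} if $t_1t_{-1}\neq0$ and $(a,b)$ is as in Lemma
\ref{model}. For such $t$, the two additional sheets of $x$ over
$\PP^1-D_0$ form a small disc $\Delta$ about $q_0$.

\begin{lemma}\label{global}
For general $t$, the cover $x:X_t\to\PP^1$ has an icosahedral structure
with the following properties.
\begin{enumerate}
\item A point $z\in X^\circ$ is adjacent to $\tau^{\pm1}z$, to
$\tau^{\pm2}z$, and to one point of $\Delta$, which depends only on the
orbit of $z$ under $\tau^2$.
\item There are seven finite branch points, each with a reflection as local
monodromy.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $D_0$ we use Lemma \ref{model}. This gives three branch points, and
(1) holds over the circle $\partial D_0$. In particular, adjacency
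identifies the double covers $X^\circ/\langle\tau^2\rangle$ and $\Delta$
over this circle. Both are restrictions of the Riemann surface of
$\sqrt x$. Hence the identification extends over the complement of
$D_0\cup D_1\cup D_{-1}$, and there we define the structure by (1).

It remains to extend it over $D_j$ for $j=\pm1$. With $y=r+t_j/r$, the
second function in (\ref{surgery}) becomes $j+r^5+t_j^5/r^5$. So there are
two critical values in $D_j$. Label the ten points of $X^\circ$ in a fibre
over $\partial D_j$ as $\tau^kz$, with $k\in\Z/10$. The points with even
$k$ lie on one of the two discs, and $\tau^2$ permutes them by multiplying
$r$ by a primitive fifth root of unity. A loop about a critical value
therefore acts on them as a reflection $k\mapsto k_0-k$ of a pentagon,
with $k_0$ even. It commutes with $\iota:k\mapsto k+5$, so the same formula
holds for odd $k$. It fixes the two points of $\Delta$. This permutation is
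a reflection of the icosahedron in a plane through these two vertices.
\end{proof}

The adjacency matrix of the icosahedron has eigenvalues
$5,\sqrt5,-1,-\sqrt5$, with multiplicities $1,3,5,3$. The eigenspace for
$\sqrt5$ consists of the linear functions. The eigenspace $E$ for
$-\sqrt5$ is its Galois conjugate, so reflections in $W$ act on $E$ as
reflections. With the labels used above, $E$ has the following basis. Two
of its elements are the functions $k\mapsto\zeta^{\pm3k}$, extended by zero
to the two remaining vertices. The third is $k\mapsto(-1)^k$, with value
$-\sqrt5$ at the vertex adjacent to the even labels and $\sqrt5$ at its
antipode.

For a holomorphic one-form $\omega$ on $X_t$, write
\[\omega=\sum_{k\geq1}c_ks^k\,\frac{ds}{s}\ \text{ at }q_\infty,
\qquad \omega=(e+O(y))\,dy\ \text{ at }q_0 .\]

\begin{lemma}\label{forms}
There is a self-adjoint endomorphism $T$ of $H^1(X_0;\Z)$, with eigenvalue
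$-\sqrt5$ of multiplicity four, which preserves $H^{1,0}(X_t)$ for all
$t\in U$. The space $V=\ker(T+\sqrt5)$ has the following properties.
\begin{enumerate}
\item A holomorphic form on $X_t$ lies in $V$ if and only if its
restriction to $X^\circ$ is a sum of eigenforms of $\tau$ with eigenvalues
$\zeta^3,\zeta^5,\zeta^7$.
\item Every such form satisfies $c_5^2=5b^2e^2$.
\item $V\cap H^{1,0}(X_0)$ is spanned by $\omega_0$ and $x\omega_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ vary in a small ball of general parameters, and apply Lemma
\ref{hecke} to the adjacency matrix. The local monodromy at $\infty$ shifts
the labels by a generator of $\Z/10$. By the description of $E$, it has no
nonzero fixed vector in $E$. Thus $-\sqrt5$ has multiplicity $7+3-6=4$. By
analytic continuation, $T$ preserves $H^{1,0}(X_t)$ for all $t\in U$. The
spaces $V\cap H^{1,0}(X_t)$ form a holomorphic vector bundle of rank two
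over $U$.

For $t$ in the ball, the vector of branches of a form $\omega$ in this
bundle has values in $E$. This gives the ``only if'' part of (1). It also
shows that the branch of $\omega$ at a point of $\Delta$ is $-\sqrt5$ times
the branch of its $\zeta^5$-component at an adjacent point. On $\Delta$ we
have $y=\pm bx^{-1/2}+\dots=\pm bs^5+\dots$. Comparing leading terms gives
$\sqrt5\,c_5=\pm5be$, which is (2). Both conclusions are analytic
identities on the bundle, so they hold over all of $U$.

On $X_0$, the eigenforms of $\tau$ for $\zeta^3,\zeta^5,\zeta^7$ which are
holomorphic away from $q_\infty$ are the multiples, by polynomials in $x$,
of
\[\omega_0,\qquad x^{-1/2}dx,\qquad x^{-3/10}(x^2-1)^{-1/5}dx .\]
These three forms have orders $12,-6,-4$ at $q_\infty$. Hence the
holomorphic eigenforms for these eigenvalues are spanned by $\omega_0$ and
$x\omega_0$, and (3) follows. The three eigenvalues are permuted by complex
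conjugation, so $V$ is the sum of the corresponding eigenspaces of $\tau$
in $H^1(X_0;\C)$. The restriction map to $H^1(X^\circ;\C)$ is injective and
commutes with $\tau$. This gives the ``if'' part of (1).
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{main}]
The pairs $(t,\omega)$ with $t\in U$ and
$0\neq\omega\in V\cap H^{1,0}(X_t)$ form a manifold of dimension seven. Let
$Z$ be the analytic subset defined by
\[c_3=c_7=e=0 .\]
It contains $z_0=(0,\omega_0)$, and its dimension at $z_0$ is at least
four.

Let $(t,\omega)\in Z$. By Lemma \ref{forms}, $c_5=0$, and $c_k=0$ unless
$k\equiv3,5,7$ mod $10$. So $\omega$ vanishes to order at least $12$ at
$q_\infty$. We also have $\iota^*\omega=-\omega$, so the zero at $q_0$ has
even order. As the genus is $8$, the divisor of $\omega$ equals
$12q_\infty+2q_0$. We obtain a holomorphic map
$f:Z\to\mathcal{E}(\iota,T)$ for the stratum $\mathcal{H}(12,2)$ and
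$\theta=-\sqrt5$.

We claim that $z_0$ is the only point in its fibre. Assume that
$f(t,\omega)=f(z_0)$. The form $x\omega$ is holomorphic on $X_t$, and it
lies in $V$ by part (1) of Lemma \ref{forms}. By part (3), the marked
isomorphism $(X_t,\omega)\to(X_0,\omega_0)$ identifies the function $x$ on
$X_t$ with an affine function of the function $x$ on $X_0$. In particular,
$x$ has degree $10$ on $X_t$, so $b=0$. It also has exactly five critical
points besides $q_\infty$. Each of the five discs thus contains a single
critical point, and (\ref{surgery}) shows that $a=t_1=t_{-1}=0$. The
critical value $t_0$ must be the midpoint of the critical values $\pm1$.
Hence $t=0$. Finally $\omega=\omega_0$, since the two forms have the same
periods.

Proposition \ref{criterion} now yields the manifold $\mathcal{N}$ through
$(X_0,\omega_0)$.
\end{proof}

\section{The manifold of type $F_4$}\label{weyl}

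Our goal in this section is to construct $\mathcal{F}$. From now on, $W$
denotes the Weyl group of type $F_4$. It has order $1152$ and contains
$-1$. Its long roots are $\pm e_i\pm e_j$, and its short roots are
$\pm e_i$ and $\frac12(\pm1,\pm1,\pm1,\pm1)$. We view roots as linear forms
on $\C^4$. The $24$ roots of each length fall into three \emph{frames},
each consisting of four mutually orthogonal pairs. Roots of the same length
in different frames are never orthogonal. By the \emph{product} of a frame
we mean the product of one root from each of its pairs.

Put $I=u_1^2+\dots+u_4^2$ and $m=I^2$. The following lemma is proved in the
appendix.

\begin{lemma}\label{invariants}
There are two triples of quartic forms $(a_1,a_2,a_3)$ and $(b_1,b_2,b_3)$
on $\C^4$, each with sum zero and each permuted by $W$, and there is an
invariant $N$ of degree six, with the following properties. Define
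invariants $A,\tilde A,B,\tilde B$ by
\[\prod_j(z-a_j)=z^3-3Az-2\tilde A,\qquad
\prod_j(z-b_j)=z^3-3Bz-2\tilde B .\]
\begin{enumerate}
\item Up to nonzero constants, the differences $a_i-a_j$ are the products
of the three long frames, and the differences $b_i-b_j$ are those of the
three short frames. Reflections in short roots fix each $a_j$, and
reflections in long roots fix each $b_j$.
\item $B-A=IN$ and $8(\tilde A-\tilde B)=m^3-6m(A+B)-3N^2$.
\item The functions $I,N,A,\tilde A$ identify $\C^4/W$ with $\C^4$.
\item The quadruple $(A,\tilde A,B,\tilde B)$ equals $(m^2,-m^3,0,0)$ on
the line through a long root, and $(0,0,m^2,m^3)$ on the line through a
short root.
\end{enumerate}
\end{lemma}

By (1), the invariants $\tilde A^2-A^3$ and $\tilde B^2-B^3$ are nonzero
multiples of the products of all long and of all short roots, respectively.

The rational function $x^3(x+2)/(2x+1)$ has critical points $0,-1,\infty$,
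with values $0,1,\infty$. For $\lambda\neq0,1$ define
\[P_\lambda=x^3(x+2)-\lambda(2x+1),\qquad
H_\lambda=\tfrac1{12}\bigl(3(P_\lambda')^2-4P_\lambda P_\lambda''\bigr),\qquad
J_\lambda=\tfrac12(P_\lambda'H_\lambda-P_\lambda H_\lambda').\]
The polynomial $P_\lambda$ has four simple roots. Explicitly,
\begin{align*}
H_\lambda&=x^4+4\lambda x^3+6\lambda x^2+4\lambda x+\lambda^2,\\
J_\lambda&=(2\lambda-1)x^6+6\lambda x^5+15\lambda x^4
+10\lambda(\lambda+1)x^3+15\lambda^2x^2+6\lambda^2x+\lambda^2(2-\lambda).
\end{align*}
Expanding gives
\begin{equation}\label{cayley}
J_\lambda^2-H_\lambda^3=4\lambda(\lambda-1)P_\lambda^3 .
\end{equation}
This is Cayley's syzygy for a binary quartic whose quadratic invariant
vanishes.

\begin{lemma}\label{curve}
Let $\lambda,\mu\in\C-\{0,1\}$ be distinct. There is a polynomial map
$\C\to\C^4/W$ along which
\begin{gather*}
I=\sqrt{3(\mu-\lambda)}\;x(x+1),\\
A=P_\mu^2H_\lambda,\qquad \tilde A=P_\mu^3J_\lambda,\qquad
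B=P_\lambda^2H_\mu,\qquad \tilde B=P_\lambda^3J_\mu .
\end{gather*}
It maps the roots of $P_\lambda$ to nonzero multiples of long roots, and
the roots of $P_\mu$ to nonzero multiples of short roots.
\end{lemma}

\begin{proof}
Define polynomials in $x$ by these formulas. Note that
\[m=I^2=\tfrac12(P_\lambda P_\mu'-P_\lambda'P_\mu).\]
At $x=0$ and $x=-1$ we have $H_\lambda=P_\lambda^2$ and $H_\mu=P_\mu^2$.
Hence $N=(B-A)/I$ is a polynomial. Its degree is at most $9$, since $A$ and
$B$ are monic of degree $12$. By Lemma \ref{invariants}, the map
$(I,N,A,\tilde A)$ gives the stated values of $B$ and $\tilde B$ provided
that the polynomial
\[R=m^4-6m^2(A+B)-8m(\tilde A-\tilde B)-3(A-B)^2\]
is zero. Its degree is at most $22$. It therefore suffices to show that $R$
vanishes to order three at each of the eight distinct roots of
$P_\lambda P_\mu$.

Let $x_1$ be a root of $P_\lambda$ and put $s=x-x_1$. At $x_1$ we have
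$H_\lambda=(P_\lambda'/2)^2$, $J_\lambda=(P_\lambda'/2)^3$ and
$m=-P_\mu P_\lambda'/2\neq0$. Thus
\begin{equation}\label{value}
(A,\tilde A,B,\tilde B)=(m^2,-m^3,0,0)\quad\text{at }x_1 .
\end{equation}
Let $a$ be the holomorphic square root of $A$ near $x_1$ with
$a+m=O(s)$. By (\ref{cayley}) and (\ref{value}),
$\tilde A=a^3+O(s^3)$. Since $B=O(s^2)$ and $\tilde B=O(s^3)$, we get
\[R=(m+a)^3(m-3a)+6B(a^2-m^2)+O(s^3)=O(s^3).\]
Exchanging $\lambda$ and $\mu$ exchanges $(A,\tilde A)$ with
$(B,\tilde B)$ and changes the sign of $m$. This preserves $R$, so the same
estimate holds at the roots of $P_\mu$. Hence $R=0$.

Where $I\neq0$, the values of $I,A,B$ determine the value of $N$. So the
last statement follows from (\ref{value}), from its analogue at the roots
of $P_\mu$, and from parts (3) and (4) of Lemma \ref{invariants}.
\end{proof}

Let $u(x)$ be a multivalued lift of this map to $\C^4$. By (\ref{cayley}),
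\begin{equation}\label{disc}
\tilde A^2-A^3=4\lambda(\lambda-1)P_\lambda^3P_\mu^6,\qquad
\tilde B^2-B^3=4\mu(\mu-1)P_\lambda^6P_\mu^3 .
\end{equation}
Thus away from the roots of $P_\lambda P_\mu$, the vector $u(x)$ lies on no
mirror and its branches are holomorphic. For $d=2,6,8,12$, the basic
invariant of degree $d$ has degree at most $3d/2$ in $x$, and the
polynomials (\ref{disc}) have degree exactly $36$. Hence the branches of
$x^{-3/2}u(x)$ extend holomorphically to $x=\infty$.

For a root $\alpha$, let $s_\alpha$ be the reflection in $\alpha$.

\begin{lemma}\label{local}
The local monodromy of $u$ at a root of $P_\lambda$ is $-s_\alpha$ for a
long root $\alpha$. At a root of $P_\mu$ it is $-s_\alpha$ for a short root
$\alpha$.
\end{lemma}

\begin{proof}
Let $x_1$ be the point in question. We measure orders of Puiseux series in
$s=x-x_1$. By Lemma \ref{curve}, a given branch of $u$ tends to a nonzero
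multiple of a root $\alpha$ of the stated length.

There are coordinates $v_1,v_2,v_3$ on $\alpha^\perp$ with the following
properties. Up to scale, the roots orthogonal to $\alpha$ and of the same
length are the $v_i$, and those of the other length are the $v_i\pm v_j$.
Each frame of the other length contains exactly one of the three pairs
$v_i\pm v_j$. For $\alpha=e_1$ take $(u_2,u_3,u_4)$, and for
$\alpha=e_1+e_2$ take $(u_1-u_2,u_3+u_4,u_3-u_4)$.

Roots which are not orthogonal to $\alpha$ have order zero along $u$. The
three quartic forms belonging to the other length are $O(s)$, by the
formulas of Lemma \ref{curve}. By (\ref{disc}), the product of their
differences has order three. So each $v_i^2-v_j^2$ has order exactly one.
Also by (\ref{disc}), the product $v_1^2v_2^2v_3^2$ has order three. If one
of the $v_i^2$ had order less than one, then all three would, which is
impossible. Hence all three have order one. We conclude that
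\[(v_1,v_2,v_3)=s^{1/2}c+o(|s|^{1/2})\]
for a vector $c\in\alpha^\perp$ whose coordinates have nonzero and pairwise
distinct squares.

The local monodromy fixes $\alpha$ and maps $c$ to $-c$, and so does
$-s_\alpha$. No mirror contains both $\alpha$ and $c$. Only the identity of
$W$ fixes a vector lying on no mirror, so the two elements coincide.
\end{proof}

Choose $x_0\in\C$ with $P_\lambda(x_0)P_\mu(x_0)\neq0$, choose
$\kappa\in\C^*$, and consider the multivalued $\C^4$-valued one-form
\[\phi=\kappa\,u(x)\sqrt{\frac{x-x_0}{P_\lambda(x)P_\mu(x)}}\;dx .\]
Its monodromy group $G$ is a subgroup of $W$. Its branches are holomorphic
at $\infty$. The local monodromy is a reflection in a long root at each
root of $P_\lambda$, a reflection in a short root at each root of $P_\mu$,
and $-1$ at $x_0$.

\begin{lemma}\label{group}
We have $G=W$.
\end{lemma}

\begin{proof}
The product of the nine local monodromies is trivial. Hence $G$ is
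generated by reflections and contains $-1$. Let $\Lambda$ be the root
system consisting of all roots $\alpha$ with $s_\alpha\in G$.

We claim that the long roots of $\Lambda$ do not lie in a single frame.
Assume to the contrary that they all divide $a_2-a_3$. Then $G$ fixes
$a_1$, and the function $(a_2-a_3)^2/P_\mu^2$ of $x$ is single valued. The
functions $a_j/P_\mu$ are the solutions of
$z^3-3H_\lambda z-2J_\lambda=0$, so this function is a nonzero polynomial
of degree at most four. But at each root of $P_\lambda$, the root $\alpha$
in Lemma \ref{local} divides $a_2-a_3$. So the polynomial vanishes there to
the same order as $v_1^2v_2^2v_3^2$, which is three. This contradiction
proves the claim. The same argument applies to the short roots.

It follows that the long roots of $\Lambda$ lie in one irreducible
component and contain a subsystem of type $A_2$, and likewise for the short
roots. If the two components were different, then $\Lambda$ would be of
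type $A_2\times A_2$, whose Weyl group does not contain $-1$. So $\Lambda$
is irreducible, with two root lengths of ratio $\sqrt2$. The types $B_n$
and $C_n$ do not contain both a long and a short $A_2$. Thus $\Lambda$ is
of type $F_4$.
\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{main}]
Let $\Omega$ be the set of short roots. Let $x:X\to\PP^1$ be the cover of
degree $24$ defined by the action of the monodromy of $\phi$ on $\Omega$.
It is connected by Lemma \ref{group}. A reflection in a long root acts on
$\Omega$ as a product of $6$ transpositions, a reflection in a short root
as a product of $9$, and $-1$ as a product of $12$. Therefore
\[2g-2=-48+4\cdot6+4\cdot9+12=24,\]
and $X$ has genus $13$.

Let $\omega$ be the one-form on $X$ with branches
$\langle\alpha,\phi\rangle$, $\alpha\in\Omega$. Near a root $x_1$ of
$P_\lambda P_\mu$ these branches are $O(|x-x_1|^{-1/2})\,dx$, so $\omega$
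is holomorphic. It vanishes to order at least two at each of the twelve
points over $x_0$. This accounts for all zeros, and hence
$(X,\omega)\in\mathcal{H}(2^{12})$. The map $\alpha\mapsto-\alpha$ defines
an involution $\iota$ of $X$ with $\iota^*\omega=-\omega$. It fixes every
zero, because the local monodromy at $x_0$ is $-1$.

Apply Lemma \ref{hecke} to the integral matrix
$M=(2\langle\alpha,\beta\rangle)_{\alpha,\beta\in\Omega}$. Its image is the
irreducible four-dimensional representation $E$ of $W$ on the linear
functions, and its trace is $48$. Hence $E=\ker(M-12)$. The eigenvalue $12$
of the resulting operator $T$ has multiplicity $8+4-8=4$. Put
$V=\ker(T-12)$. The form $\omega/(x-x_0)$ is holomorphic as well, and both
forms have their vector of branches in $E$. Thus
\begin{equation}\label{pencil}
V\cap H^{1,0}(X)=\C\,\omega\oplus\C\,\frac{\omega}{x-x_0}.
\end{equation}

Let $(\lambda,\mu,x_0,\kappa)$ vary in a small polydisc $Z\subset\C^4$. We
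obtain a holomorphic map $f:Z\to\mathcal{E}(\iota,T)$, with $\theta=12$. We
claim that its fibres are finite.

Assume that $(\lambda,\mu,x_0,\kappa)$ and
$(\lambda',\mu',x_0',\kappa')$ have the same image. By (\ref{pencil}), the
two functions $x$ differ by a M\"obius transformation $h$. The three kinds
of branch points have different cycle types. So $h$ maps $x_0$ to $x_0'$,
the roots of $P_\lambda$ to those of $P_{\lambda'}$, and the roots of
$P_\mu$ to those of $P_{\mu'}$. A pencil of divisors is spanned by any two
of its members. Hence $h$ permutes the fibres of $x^3(x+2)/(2x+1)$, and so
it permutes the critical points $0,-1,\infty$. This leaves at most six
choices for $h$. Each of them determines $\lambda',\mu',x_0'$, and then
there are finitely many choices for $\kappa'$. The claim follows, and
Proposition \ref{criterion} yields the manifold $\mathcal{F}$.
\end{proof}

\section{Primitive Teichm\"uller curves}\label{teich}

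We keep the notation of the last proof. Let
$\tilde{\mathcal{F}}\subset\mathcal{E}(\iota,T)$ be the component of
${\rm Per}^{-1}(V)$ which contains $f(Z)$. The set $f(Z)$ is open in
$\tilde{\mathcal{F}}$, because $f$ has finite fibres and the dimensions
agree. The space $V$ is symplectic and defined over $\Q$. Write $V_\Q$ and
$V_\R$ for its rational and real points.

\begin{lemma}\label{primitive}
Let $(X,\omega)\in f(Z)$, and assume that the class of $\omega$ lies in no
proper rational subspace of $V$. Then $(X,\omega)$ is primitive.
\end{lemma}

\begin{proof}
Let $\pi:X\to X'$ be holomorphic, with $\omega=\pi^*\omega'$. The rational
subspace $\pi^*H^1(X';\C)$ contains $\omega$, and hence it contains $V$. By
(\ref{pencil}), the form $\omega/(x-x_0)$ is a pull-back too. Therefore the
functions $x$ and $\omega/dx$ factor through $\pi$.

The values of $\phi/dx$ span a nonzero $W$-invariant subspace of $\C^4$,
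which is all of $\C^4$. So the $24$ branches $\langle\alpha,\phi\rangle$ of
$\omega$ are pairwise distinct. Thus $x$ and $\omega/dx$ generate the
function field of $X$, and $\pi$ has degree one.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
By Lemma \ref{primitive}, the manifold $\mathcal{F}$ contains primitive
differentials. It is not the lift of a stratum of quadratic differentials,
since in genus $13$ such a lift has rank at least $6$.

The manifold $\mathcal{N}$ is not defined over $\Q$, so it is not such a
lift either. Its rank is two, so its general point does not cover a torus.
Assume that a surface in $\mathcal{H}(12,2)$ covers a translation surface
with a cone point of angle $2\pi k>2\pi$. Each preimage of this point has
cone angle $2\pi kd$, where $d$ is the local degree, and $kd\in\{3,13\}$.
These are distinct primes. So there is a single preimage, with $d=1$, and
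the cover is trivial.
\end{proof}

The next lemma is McMullen's argument from genus two \cite{McM03}; compare
\cite{MMW17,EFW18}.

\begin{lemma}\label{closed}
Let $(X,\omega)\in\tilde{\mathcal{F}}$. Let $R$ be a self-adjoint
endomorphism of $V_\Q$ which is not a scalar, and assume that
$R\omega=\theta\omega$ for some $\theta\in\R$. Then the $GL^+(2,\R)$-orbit
of $(X,\omega)$ in $\mathcal{Q}$ is closed, with field of definition
$\Q(\theta)$.
\end{lemma}

\begin{proof}
Let $L\subset V_\R$ be the symplectic plane spanned by the real and
imaginary parts of $\omega$, and let $L'$ be its symplectic complement in
$V_\R$. Then $R$ acts on $L$ by $\theta$ and preserves $L'$. A self-adjoint
endomorphism of a symplectic plane is a scalar, so $R$ acts on $L'$ by some
$\theta'\neq\theta$. Extend $R$ to $H^1(X;\Q)$ by an integer different from
$\theta$ on $V^\perp$. After scaling, we may assume that $R$ is integral.
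The eigenvalue $\theta$ then has multiplicity two.

The orbit of $(X,\omega)$ in $\tilde{\mathcal{Q}}$ is a complex surface
contained in $\tilde{\mathcal{F}}\subset\mathcal{E}(\iota,T)$. At each of
its points, $V_\R$ and $L$ are invariant under the Hodge star operator.
Hence so are $L'$ and $V_\R^\perp$, and $R$ preserves $H^{1,0}$. Thus the
orbit lies in $\mathcal{E}(\iota,R)$, and Proposition \ref{criterion}
applies with $n=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
Let $K=\Q(\sqrt d)$. The space $K^2$ with the form
${\rm tr}_{K/\Q}\circ\det$ is a rational symplectic space of dimension
four, so it is isomorphic to $V_\Q$. Multiplication by $\sqrt d$ thus gives
a self-adjoint endomorphism $R$ of $V_\Q$. Its eigenspace for $\sqrt d$ is
a symplectic plane $L\subset V_\R$, which together with its Galois
conjugate spans $V_\R$.

The group $Sp(V_\Q)$ is dense in $Sp(V_\R)$, which acts transitively on
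symplectic planes. So for a dense set of points $(X,\omega)\in f(Z)$, the
real and imaginary parts of $\omega$ span $\gamma L$ for some
$\gamma\in Sp(V_\Q)$. Each such point is primitive by Lemma
\ref{primitive}. By Lemma \ref{closed}, applied to $\gamma R\gamma^{-1}$,
its orbit is closed and has field of definition $K$. For a closed orbit,
this field is the trace field \cite{KS00,W14}.

Finitely many closed orbits cannot be dense in an open subset of the
four-dimensional manifold $\mathcal{F}$, so there are infinitely many such
orbits. A Teichm\"uller curve determines the orbit which generates it, and
the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{periodic}]
Lift the periodic orbit to a flow line in $\tilde{\mathcal{F}}$ through a
point $(X,\omega)$. This line is invariant under a pseudo-Anosov mapping
class $\psi$. All images $\psi^k\tilde{\mathcal{F}}$ contain the line, and
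they form a locally finite family by the proof of Proposition
\ref{criterion}. After replacing $\psi$ by a power, we may therefore assume
that $\psi^*$ preserves $V$.

The endomorphism $R=\psi^*+(\psi^*)^{-1}$ of $V_\Q$ is self-adjoint. It
satisfies $R\omega=(\delta+\delta^{-1})\omega$, where $\delta>1$ is the
stretch factor of $\psi$. Since $\delta$ is a simple eigenvalue of $\psi^*$
\cite{McM03}, $R$ is not a scalar. The corollary now follows from Lemma
\ref{closed}.
\end{proof}

\appendix
\section{Invariants of the Weyl group of type $F_4$}

This appendix contains the proof of Lemma \ref{invariants}. The material is
classical in substance: eliminating $N$ from part (2) of the lemma gives
the equation of the Igusa quartic. We use the identity
\begin{equation}\label{product}
\prod(z_1\pm z_2\pm z_3\pm z_4)
=2\sum z_i^4-\Bigl(\sum z_i^2\Bigr)^2+8z_1z_2z_3z_4 ,
\end{equation}
where the product runs over the four choices with an even number of minus
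signs.

Put
\[w_1=u_1^2+u_2^2-u_3^2-u_4^2,\quad
w_2=u_1^2-u_2^2+u_3^2-u_4^2,\quad
w_3=u_1^2-u_2^2-u_3^2+u_4^2,\]
and let $\sigma=\sum w_j^2$, $w=w_1w_2w_3$ and $\rho=u_1u_2u_3u_4$. Define
\[a_j=\sigma-3w_j^2,\qquad b_1=\sigma-m=4\sum u_i^4-2m,\qquad
b_2,b_3=-\tfrac12b_1\pm24\rho .\]
Both triples have sum zero. We have
\[a_1-a_2=-12(u_1^2-u_4^2)(u_2^2-u_3^2),\]
and similarly for the other differences of the $a_j$. Moreover
$b_2-b_3=48\rho$. By (\ref{product}), the differences $b_1-b_2$ and
$b_1-b_3$ are $48$ times the products of the other two short frames.

Thus $W$ permutes the three differences of each triple up to sign. Up to
scale there is only one linear relation among these differences. So an
element of $W$ acts on each triple as a permutation times a sign, and this
sign is a character of $W$. The character is trivial on the signed
permutations of the coordinates. These include reflections from both
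conjugacy classes, so it is trivial on $W$. The reflection in $e_1$ fixes
each $a_j$, the reflection in $e_1-e_2$ fixes each $b_j$, and the same then
holds for their conjugates. This proves (1).

The four forms $4u_i^2$ are the factors of (\ref{product}) for
$z=(I,w_1,w_2,w_3)$. Since $\sum w_j^4=(\sigma^2+2A)/3$, we obtain
\[256\rho^2=m^2-2m\sigma-\tfrac13\sigma^2+\tfrac43A+8Iw .\]
Consequently
\[B=\tfrac14b_1^2+192\rho^2=A+m^2-2m\sigma+6Iw=A+IN,\]
where $N=6w-I(m+2b_1)$. The form $N=(B-A)/I$ is invariant.

Next we have $27w^2=\prod_j(\sigma-a_j)=\sigma^3-3A\sigma-2\tilde A$.
Substituting $6w=N+I(m+2b_1)$ and $\sigma=m+b_1$ gives
\[3N^2+6(B-A)(m+2b_1)+3m(m+2b_1)^2
=4(m+b_1)^3-12A(m+b_1)-8\tilde A .\]
With $b_1^3-3Bb_1=2\tilde B$, this reduces to the second identity in (2).

If $I,N,A,\tilde A$ all vanish at $u$, then so do $B$ and $\tilde B$, by
(2). Then all $a_j$ and $b_j$ vanish. This gives $\sigma=0$, then
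$w_1=w_2=w_3=0$, and finally $u=0$. So the four invariants form a
homogeneous system of parameters. The product of their degrees is
$2\cdot6\cdot8\cdot12=|W|$, and hence they generate the ring of invariants
\cite[Chapter 3]{Hu90}. This proves (3).

At $u=e_1+e_2$ we have $m=4$, $(a_j)=(-8,4,4)$ and $(b_j)=(0,0,0)$. At
$u=e_1$ we have $m=1$, $(a_j)=(0,0,0)$ and $(b_j)=(2,-1,-1)$. Part (4)
follows by homogeneity and invariance. \qed

\end{document}
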